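\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\title{The Critical Dimension of Three-Point Patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the largest Hausdorff dimension of a subset of the line that contains no nontrivial zero of a given analytic function of three variables. We characterize the functions for which this critical dimension is $1$. Every other nonsingular function has a contact order $d\ge 2$, the model being the pattern $x,\,x+t,\,x+t^d$. We show that its critical dimension is
\[ 1-(1+o(1))\frac{\log\log d}{\log d}, \]
uniformly in the function. The critical dimension of a nonsingular function is always at least $3/5$, and for $x,\,x+t,\,x+t^2$ it lies in $[2/3,1)$. Thus the exponent $1/2$ of Fraser and Pramanik is never optimal for one such function, which settles the question they raised for the quadratic pattern.
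\end{abstract}
\maketitle

\section{Introduction}

How large can a subset of $\R$ be if it contains no nontrivial solution of an equation $f(x_1,\dots,x_v)=0$? When size means Hausdorff dimension and the equation is linear, the answer is often as large as possible: Keleti \cite{K98,K08} built sets of dimension $1$ that omit any countable list of three-point linear patterns. For nonlinear equations there are two general constructions. M\'ath\'e \cite{M17} avoids countably many rational polynomials of degree at most $d$ with a set of dimension $1/d$. Fraser and Pramanik \cite{FP18} avoid countably many nonsingular functions of $v$ variables with a set of dimension $1/(v-1)$; see \cite{DPZ} for rough patterns. Both constructions give $1/2$ for
\[ f(x_1,x_2,x_3)=(x_3-x_1)-(x_2-x_1)^2, \]
and \cite{FP18} leaves open whether this is optimal.

The opposite direction begins with Bourgain's theorem \cite{B88} on the patterns $x,\,x+t,\,x+t^d$ in sets of positive density. In sets of measure zero, polynomial patterns have been found under hypotheses on Fourier decay or on Hausdorff content \cite{FGP,KO}. Kuca, Orponen and Sahlsten \cite{KOS} showed that dimension alone forces a parabolic two-point pattern in the plane. Their method was applied to three-point patterns on the line by Zhu \cite{Z}, for quadratics, and by Choudhary, Liang and Shen \cite{CLS}, who prove that a set of dimension close to $1$ contains $x,\,x-t,\,x-\lambda^{-1}\gamma(\lambda t)$ for a large class of curves $\gamma$. There the dilation $\lambda$ depends on the set. None of these results indicates where the true threshold lies.

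This paper treats a single analytic function of three variables. We decide when its zeros can be avoided in dimensions arbitrarily close to $1$. For the remaining nonsingular functions we prove upper and lower bounds that match asymptotically. The answer runs against the trend suggested by the bound $1/d$: patterns of high degree are the easiest to avoid.

\subsection{Main results}
Let $f\not\equiv0$ be real analytic on a connected neighbourhood of $[0,1]^3$. A zero of $f$ is \emph{nontrivial} if its coordinates are distinct. The \emph{critical dimension} of $f$ is
\[ s(f)=\sup\{\dim E: E\subseteq[0,1]\text{ compact},\ E^3\text{ contains no nontrivial zero of }f\}, \]
where $\dim$ is Hausdorff dimension. We say that $f$ has \emph{contact order} $d\ge2$ if, for $x\in[0,1]$,
\[ \partial_3f(x,x,x)\ne0\quad\text{and}\quad f(x,x+t,x)=a(x)t^d+O(t^{d+1}),\qquad a\not\equiv0 . \]
The basic example is $x_3-x_1-(x_2-x_1)^d$.

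\begin{theorem}\label{main}
There are absolute constants $c_0,C,d_0>0$ such that every $f$ of contact order $d$ has the following properties.
\begin{enumerate}[(a)]
\item If $d\ge d_0$, then
\[ \frac{\log\log d-3\log\log\log d-C}{\log d}\le 1-s(f)\le\frac{\log\log d+C}{\log d}. \]
\item For every $d\ge2$, $\ \dfrac{d+1}{2d+1}\le s(f)\le1-\dfrac{c_0}{\log d}$.
\item If $d=2$, then $s(f)\ge2/3$.
\end{enumerate}
\end{theorem}

The next result allows singular functions. It also shows that Theorem \ref{main} covers every nonsingular function with $s(f)<1$.

\begin{theorem}\label{criterion}
We have $s(f)=1$ if and only if there are a nondegenerate interval $I\subseteq[0,1]$ and $K<\infty$ such that every nontrivial zero of $f$ in $I^3$ satisfies
\begin{equation}\label{nocusp}
\max_{i\ne j}|x_i-x_j|\le K\min_{i\ne j}|x_i-x_j|.
\end{equation}
If $\nabla f$ does not vanish on the zero set of $f$ and $s(f)<1$, then $f$ has a contact order after a permutation of its variables.
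\end{theorem}

The upper bounds for $s(f)$ come from an existence theorem that needs neither analyticity nor an integer exponent.

\begin{theorem}\label{existence}
For every real $d>1$ there is $\theta_d>0$ with the following property. Let $E\subset\R$ be compact with $\dim E>1-\theta_d$, and let
\[ g(x,t)=t^d\,c(x,t^{1/p}), \]
where $p\in\mathbb N$ and $c$ is smooth and positive near $E\times\{0\}$. Then $E$ contains triples $x,\,x+t,\,x+g(x,t)$ with $t>0$ arbitrarily small. One can take $\theta_d=c_0/\log d$ for $d\ge2$, and $\theta_d=(\log\log d-3\log\log\log d-C)/\log d$ for $d\ge d_0$.
\end{theorem}

\noindent\emph{Remarks:}
\begin{enumerate}[(a)]
\item Together, Theorems \ref{main} and \ref{criterion} give $s(f)\ge3/5$ for every nonsingular $f$.
\item By Theorem \ref{main}(a), there is no $\varepsilon>0$ such that dimension greater than $1-\varepsilon$ forces $x,\,x+t,\,x+t^d$ for all $d$.
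\item In Theorem \ref{existence} the pattern is prescribed in advance and the only hypothesis on $E$ is its dimension. The threshold does not depend on the coefficient $c$.
\item We do not determine $s(f)$ exactly for any fixed contact order. Our constructions work at small scales near the diagonal, so they do not improve \cite{FP18} for arbitrary countable families.
\end{enumerate}

\subsection{Layout}
Section \ref{examples} gives examples and explains the origin of the quantity $\log\log d/\log d$. Section \ref{blocks} contains the building blocks for avoiding sets, and Section \ref{construction} assembles them. Theorem \ref{existence} is proved in Section \ref{zeros}, and Theorems \ref{main} and \ref{criterion} in Section \ref{proofs}. The appendix describes an analytic zero set near the diagonal.

\section{Examples}\label{examples}

\subsection{Polynomial progressions}
Let $P$ be a nonlinear real polynomial with $P(0)=0$. The pattern $x,\,x+t,\,x+P(t)$ is the zero set of $f=x_3-x_1-P(x_2-x_1)$. If $P'(0)\notin\{0,1\}$, then \eqref{nocusp} holds on short intervals and $s(f)=1$. If $P'(0)=0$, the contact order is the order of vanishing of $P$ at $0$. If $P'(0)=1$, it is the order of vanishing of $P(t)-t$, once $x_1$ and $x_2$ are exchanged. So $P(t)=2t+t^2$ has critical dimension $1$, while $P(t)=t+t^2$ has critical dimension in $[2/3,1)$.

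The pattern $x,\,x+t^2,\,x+t^3$ is the zero set of the singular function $(x_3-x_1)^2-(x_2-x_1)^3$. It violates \eqref{nocusp} on every interval, so its critical dimension is less than $1$.

\subsection{Isosceles triangles on a curve}
Let $\gamma$ be a regular analytic curve in $\R^n$ and $f=|\gamma(x_1)-\gamma(x_2)|^2-|\gamma(x_2)-\gamma(x_3)|^2$. On a short interval, a nontrivial zero is an approximate arithmetic progression with $x_2$ in the middle. Hence $s(f)=1$, whereas \cite{FP18} gives the lower bound $\log2/\log3$. This case can also be read off from the work of J.~Fraser, Shmerkin and Yavicoli \cite{FSY} on approximate progressions. A related full-dimensional example appears in \cite{CLS}.

\subsection{Discussion on optimality}
Here is an informal account of Theorem \ref{main}(a). As $t$ runs through one dyadic scale, $t^d$ runs through $d$ of them. The scale of $t^d$ is therefore determined by $t$ up to relative accuracy $1/d$. A set of dimension $1-\theta$ can arrange that its differences occupy a fraction $d^{-\theta}$ of the positions visible at this accuracy, but no less. It can also afford to have no differences at all on a fraction of about $\theta$ of all scales. The pattern is avoided if each occupied position is sent to an empty scale, which requires $d^{-\theta}\lesssim\theta$. This gives $\theta\approx\log\log d/\log d$. The work in Section \ref{zeros} is to show that no finer structure does better.

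\section{Avoidance on a single scale}\label{blocks}

A \emph{constraint} is a pair $(p,F)$, where $F\subset\R$ is a compact set of positive measure contained in an interval of length $p$. Its \emph{range} is $p$ and its \emph{cost} is $\log(11p/|F|)$. A set $E$ \emph{obeys} the constraint if every subset of $E$ of diameter at most $p$ lies in a translate of $F$.

\subsection{Imposing many constraints}
Costs add, however the constraints overlap. The proof uses random multiplicative measures in the manner of Kahane \cite{Kah}.

\begin{lemma}\label{glue}
Let $(p_k,F_k)$ be constraints with $p_k\to0$, and suppose that
\[ \limsup_{r\to0}\frac1{\log(1/r)}\sum_{k:\,p_k\ge r}\operatorname{cost}(p_k,F_k)<\theta<1 . \]
Then some compact set of dimension at least $1-\theta$ obeys all of them.
\end{lemma}

\begin{proof}
Assume $F_k\subseteq[0,p_k]$. Independently for each $k$, take a Poisson process of intensity $1/(4p_k)$ and retain the points that have no other point of the process within distance $2p_k$. Let $R_k$ be the union of the translates of $F_k$ by the retained points. These translates are more than $p_k$ apart, so $R_k$ is closed and obeys $(p_k,F_k)$. The event $x\in R_k$ has probability $q_k=|F_k|/(4ep_k)\ge |F_k|/(11p_k)$. The events $x\in R_k$ and $y\in R_k$ are independent if $|x-y|>5p_k$.

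Let $\mu_n$ have density $\prod_{k\le n}q_k^{-1}1_{R_k}$ on $[0,1]$. Its expected mass is $1$, and
\[ \mathbb E\iint\frac{d\mu_n(x)\,d\mu_n(y)}{|x-y|^{1-\theta}}\le\int_0^1\!\!\int_0^1\frac1{|x-y|^{1-\theta}}\prod_{5p_k\ge|x-y|}q_k^{-1}\,dx\,dy<\infty, \]
uniformly in $n$. The energy dominates the square of the mass. By the Paley--Zygmund and Markov inequalities, there is $C'$ such that, with probability bounded below, $\mu_n$ has mass at least $1/2$ and energy at most $C'$. For some outcome this happens for infinitely many $n$. A weak limit of these $\mu_n$ is a nonzero measure of finite $(1-\theta)$-energy on $[0,1]\cap\bigcap_kR_k$.
\end{proof}

We will use two elementary constraints repeatedly.
\begin{itemize}
\item $\mathrm{Gap}(a,b)=(b,[0,a/2])$, for $a\le b$. It excludes differences in $[a,b]$ and costs $\log(22b/a)$.
\item $\mathrm{Lat}(p,h,r)=(p,\{x\in[0,p]:\dist(x,h\Z)\le r/2\})$, for $r\le h\le p$. It forces each difference of size at most $p$ to lie within $r$ of $h\Z$, and costs at most $\log(22h/r)$.
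\end{itemize}
Neighbourhoods of lattices also underlie the constructions in \cite{K98,M17}.

\subsection{Building block for a linear equation}
The next statement adapts Behrend's construction \cite{Beh}, in the toral form of \cite{GW}, to an arbitrary real ratio. For related results see \cite{FSY,LP}.

\begin{proposition}\label{behrend}
Let $\gamma\in(0,1)$ and $\varepsilon>0$. For some arbitrarily small $\delta>0$ there is a compact $F\subseteq[0,1]$ with $|F|\ge\delta^\varepsilon$ containing no $x,y,z$ with $z-x=\gamma(y-x)$ and $|y-x|\ge\delta$.
\end{proposition}

\begin{proof}
If $\gamma$ is algebraic, let $P\in\Z[T]$ be its minimal polynomial, $k$ the degree of $P$, and $\mathcal R=\{\gamma\}$. Otherwise fix $k\ge9/\varepsilon$, a set $\mathcal R$ of $k$ points in $(0,1)$, and $P=\prod_{r\in\mathcal R}(T-r)$. The polynomials $P_r=P/(T-r)$, $r\in\mathcal R$, are linearly independent and have degree $k-1$. For $u\in\R$ let $\ell_u$ be the linear functional on polynomials of degree at most $k$ for which $\ell_u(T^j)$ is the fractional part of $\gamma^ju$. Constants in this proof depend on $P$.

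Fix an integer $B\ge8$ exceeding the sum of the absolute values of the coefficients of $P$. Let $\eta$ be small, $n$ large, $\delta=\eta^{|\mathcal R|n/3}$, and $\lambda_1,\dots,\lambda_n>0$. Colour $x\in[0,1]$ by recording
\begin{enumerate}[(i)]
\item each $\ell_{\lambda_ix}(T^j)$, $0\le j\le k$, to accuracy $1/B$;
\item each $\ell_{\lambda_ix}(P)$ to accuracy $\eta^2$, if $\gamma$ is transcendental;
\item each $n^{-1}\sum_i\ell_{\lambda_ix}(P_r)^2$, $r\in\mathcal R$, to accuracy $\eta^2$.
\end{enumerate}
There are at most $C(\eta)C^n$ colours in the algebraic case and $C(\eta)(C\eta^{-2})^n$ in the transcendental case. For small $\eta$ and large $n$ this is at most $\delta^{-\varepsilon}/2$. So some colour class contains a compact set $F$ of measure at least $\delta^\varepsilon$.

Suppose that $x,y,z\in F$ and $z-x=\gamma(y-x)$. Put $a_i=\ell_{\lambda_iy}-\ell_{\lambda_ix}$ and $b_i=\ell_{\lambda_iz}-\ell_{\lambda_ix}$. By (i), $a_i(T^j)$ is the residue of $\gamma^j\lambda_i(y-x)$ in $(-1/B,1/B)$, and $b_i(T^j)=a_i(T^{j+1})$ for $j<k$. Hence
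\[ b_i(P_r)=a_i(TP_r)=r\,a_i(P_r)+a_i(P). \]
In the algebraic case $a_i(P)$ is an integer of modulus less than $1$, so it vanishes. Otherwise $|a_i(P)|\le\eta^2$ by (ii). The values $X_i,Y_i,Z_i$ of $\ell_{\lambda_ix},\ell_{\lambda_iy},\ell_{\lambda_iz}$ at $P_r$ therefore satisfy $Z_i=(1-r)X_i+rY_i+O(\eta^2)$, and
\[ r(1-r)(X_i-Y_i)^2=(1-r)X_i^2+rY_i^2-Z_i^2+O(\eta^2). \]
Averaging in $i$ and using (iii), we find that for at least half of the indices $i$ we have $|a_i(P_r)|\le C\eta$ for all $r\in\mathcal R$.

For such $i$, the $\eta$-neighbourhood of $\lambda_i|y-x|$ lies in a set $U\subset\R$ defined by requiring $(\gamma^ju)_{0\le j<k}\bmod1$ to lie in a fixed polytope of volume $O(\eta^{|\mathcal R|})$. This flow is equidistributed. So there is $A=A(\eta)\ge 1$ with $|U\cap[0,A']|\le C\eta^{|\mathcal R|}A'$ for all $A'\ge A$. Choose the $\lambda_i$ independently and uniformly in $[0,A/\delta]$. For fixed $t\in[\delta,1]$, the probability that half of the numbers $\lambda_it$ lie in $U$ is at most $2^n(C\eta^{|\mathcal R|})^{n/2}$. An $(\eta\delta/A)$-net of $[\delta,1]$ has $O(A/(\eta\delta))$ points. For small $\eta$ and large $n$, a union bound gives a choice of the $\lambda_i$ for which this happens at no point of the net. Then $|y-x|<\delta$.
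\end{proof}

\section{Construction of the avoiding sets}\label{construction}

\begin{proposition}\label{avoid}
Let $d\ge2$. There is a compact set $E$ with $\dim E\ge s$ such that no positive $t,w\in E-E$ satisfy
\begin{equation}\label{approx}
|w-t^d|\le t^{d+1/2},
\end{equation}
in each of the following cases:
\begin{enumerate}[(a)]
\item $d\ge d_0$ and $s=1-(\log\log d+C)/\log d$;
\item $s<(d+1)/(2d+1)$;
\item $d=2$ and $s<2/3$.
\end{enumerate}
\end{proposition}

Lemma \ref{glue} provides a measure of finite energy on $E$, so we may pass to a piece of $E$ of small diameter. It therefore suffices to exclude small $t$. In particular \eqref{approx} implies $t^d/2\le w\le2t^d$.

\subsection{Large contact order}
We prove (a). Let $\eta=1/\log d$ and $h_k=d^{-k-1}/\eta$. For each $k\ge1$ impose $\mathrm{Lat}(d^{-k},h_k,\eta h_k)$, which costs at most $\log(22\log d)$. A difference $t\in(d^{-k-1},d^{-k}]$ then satisfies $|t-ih_k|\le\eta h_k$ for an integer $1\le i\le\eta d+\eta$. For each such $i$ impose
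\[ \mathrm{Gap}\bigl(\tfrac12(i-\eta)^dh_k^d,\ 2(i+\eta)^dh_k^d\bigr). \]
This excludes \eqref{approx}.

The $i$th gap costs $O(1+d\eta/i)$, so the gaps belonging to a given $k$ cost $O(\eta d\log d)=O(d)$ in total. Their ranges are at most $2(2d^{-k})^d$. Thus, among the constraints of range at least $r$, there are $\log(1/r)/\log d+O(1)$ lattices, and the gaps come from $\log(1/r)/(d\log d)+O(1)$ values of $k$. The upper limit in Lemma \ref{glue} is at most $(\log\log d+O(1))/\log d$.

\subsection{A system of cells}
For (b) and (c) we organize the values of $\log(1/t)$ into cells. Fix $P,\beta>0$ and a large number $U$. A \emph{cell} of generation $k\ge0$ is an interval
\[ [u,u+PL],\qquad L=d^k,\quad u=(mP-k\beta)L,\quad m\in\Z. \]
Its \emph{child} is the cell of generation $k+1$ with the same $m$. We denote the parameters of the child by primes, so $L'=dL$ and $u'=d(u-\beta L)$. A cell is \emph{active} if it meets $[UL,dUL]$, and \emph{used} if it meets $[(U-\beta)L,dUL]$. The active cells cover $[U,\infty)$, and the child of an active cell is used.

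Suppose that each used cell carries constraints of range $O(e^{-u})$ and total cost at most $AL+O(1)$. Then the upper limit in Lemma \ref{glue} is at most
\begin{equation}\label{cellcost}
A/P+O(1/U).
\end{equation}
Indeed, the used cells of generation $k$ lie within $O(d^k)$ of $[Ud^k,Ud^{k+1}]$. Those with $u\le u^*$ have $d^k=O(u^*/U)$, so there are $O(U\log u^*)$ of them and their total length is at most $u^*(1+O(1/U))$.

In both cases below, $\epsilon>0$ is a small constant chosen before $U$. We suppose that $t,w\in E-E$ satisfy \eqref{approx} and that $\log(1/t)$ lies in the active cell $[u,u+PL]$, and we derive a contradiction. We write $v=u+(P-1)L$, so that the cell ends at $v+L$. For large $U$,
\begin{equation}\label{tolerance}
|w-t^d|\le e^{-du-u/2}\le\epsilon e^{-dv}.
\end{equation}

\subsection{Arbitrary contact order}
We prove (b). Take $P=2+1/d$ and $\beta=1$, so that
\[ v'=du+L,\qquad v'+L'=dv. \]
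On each used cell impose $\mathrm{Lat}(e^{-u},h,\epsilon e^{-v-L})$, with a spacing $h\in[e^{-v},2e^{-v}]$. The cost is $L+O(1)$. We choose the spacings one generation at a time, so that for every active cell
\begin{equation}\label{misalign}
\dist\bigl((ih')^{1/d},h\Z\bigr)>3\epsilon e^{-v-L}\qquad\text{for all integers }1\le i\le3e^L .
\end{equation}
To see that this is possible, fix $h$ and choose $h'$ uniformly at random. Then $(ih')^{1/d}/h$ is distributed, with density comparable to uniform, on an interval of length at least $1/C(d)$. So \eqref{misalign} fails for a given $i$ with probability at most $C(d)\epsilon e^{-L}$, and a union bound applies when $\epsilon$ is small.

Now $t$ lies within $\epsilon e^{-v-L}$ of a multiple of $h$. This multiple is nonzero because $t\ge e^{-v-L}$. Hence $t\ge e^{-v}/2$ and
\[ 2^{-d-1}e^{-dv}\le w\le2e^{-du}\le e^{-u'}. \]
The constraint of the child gives $|w-ih'|\le\epsilon e^{-dv}$, where $1\le i\le3e^L$ if $\epsilon<2^{-d-1}$. Put $t_i=(ih')^{1/d}\ge e^{-u-L/d}$. By \eqref{tolerance},
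\[ |t-t_i|\le\frac{|t^d-t_i^d|}{t_i^{d-1}}\le2\epsilon e^{-v-(d-1)L}\le2\epsilon e^{-v-L}. \]
This contradicts \eqref{misalign}. By \eqref{cellcost} we obtain every dimension below $1-1/P=(d+1)/(2d+1)$.

\subsection{The quadratic pattern}
We prove (c). We use an idea of Pohoata \cite{Po}: in a totally real field, an element of trace zero is never a nonzero square.

Let $K\subset\R$ be a totally real number field of degree $D\ge2$. Let $B(R)$ be the set of integers of $K$ whose conjugates all have modulus at most $R$, and let $B_0(R)$ be the subset of trace zero. For $R\ge1$ these sets have cardinality comparable to $R^D$ and $R^{D-1}$ respectively, with constants depending on $K$. Taking norms shows that
\begin{equation}\label{norm}
|\alpha|\ge R^{1-D}\qquad\text{for }0\ne\alpha\in B(R).
\end{equation}

Take $P=3$, $\beta=2$ and $\epsilon=6^{-D}$, so that $v=u+2L$ and $v'=2u$. Put $R=e^{L/D}$ and $a=e^{-u-L}/R$. On each used cell impose
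\[ \bigl(3e^{-u-L},\ aB(R)+[0,\epsilon e^{-v-L}]\bigr)\quad\text{and}\quad\mathrm{Gap}(2^{-D}e^{-v},2e^{-v}). \]
By \eqref{norm}, the points of $aB(R)$ are $2^{1-D}e^{-v}$-separated. So these two constraints cost $L+O(1)$, and together they exclude all differences in $(\epsilon e^{-v-L},2e^{-v}]$. For each active cell impose also
\[ \bigl(3e^{-2u-2L},\ a^2B_0(R^2)+[0,\epsilon e^{-2v}]\bigr). \]
The points of $a^2B_0(R^2)$ are $2^{1-D}e^{-2v}$-separated, so this costs $2\log R+O(1)=L'/D+O(1)$. We charge it to the child.

If $t\ge e^{-u-L}$, then $\frac12e^{-v'-L'}\le w\le2e^{-v'}$, which the child excludes. If $t<e^{-u-L}$, then
\[ |t-a\alpha|\le\epsilon e^{-v-L},\qquad|w-a^2\alpha_0|\le\epsilon e^{-2v} \]
for some $0\ne\alpha\in B(2R)$ and $\alpha_0\in B_0(2R^2)$. The first inequality gives $|t^2-a^2\alpha^2|\le3\epsilon e^{-2v}$. With \eqref{tolerance} we get $a^2|\alpha^2-\alpha_0|\le5\epsilon e^{-2v}$. But $\alpha^2-\alpha_0\in B(6R^2)$ has positive trace, so \eqref{norm} gives $a^2|\alpha^2-\alpha_0|\ge6^{1-D}e^{-2v}$. This is a contradiction. We may take $A=1+1/D$ in \eqref{cellcost}, and letting $D$ and $U$ grow completes the proof of Proposition \ref{avoid}. \qed

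\section{Proof of Theorem \ref{existence}}\label{zeros}

In this section implicit constants are absolute when $d\ge2$, and may depend on $d$ when $1<d<2$. Set $\kappa=1/200$. We will prove the conclusion of the theorem under the assumption that $\dim E>1-\theta$ and that there is $\theta_1\in(\theta,\kappa]$ with
\begin{equation}\label{condition}
\sqrt\theta\le c_1\delta,\qquad\theta\,(1+\theta_1\log d)\,d^{\theta_1}\le c_1\delta,\qquad\text{where }\delta=1-\theta/\theta_1.
\end{equation}
Here $c_1$ is a small constant.

This implies the theorem. For $\theta_1=2\theta$, condition \eqref{condition} holds whenever $\theta$ is small in terms of $d$, and it holds with $\theta=c_0/\log d$ when $d\ge2$. For large $d$, write $\mathcal L=\log\log d$ and take
\[ \theta=\frac{\mathcal L-3\log\mathcal L-C}{\log d},\qquad\theta_1=\theta+\frac1{\log d}. \]
Then $\delta\ge1/\mathcal L$, while the left side of the second inequality in \eqref{condition} is at most $2e^{1-C}/\mathcal L$.

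After passing to a small piece of $E$ and making an affine change of variable, we may assume that $E\subset(0,1)$ and $1/2\le c\le2$. We may also assume that $c$ is defined on $\R^2$ and has bounded derivatives. By Frostman's lemma, $E$ carries a probability measure $\mu$ with $\mu(Q)\le A|Q|^{1-\theta}$ for all intervals $Q$. Let $Q_n(X)$ be the half-open dyadic interval of length $2^{-n}$ containing $X$.

\subsection{Saturated intervals}
For a dyadic interval $Q$ and $0<\eta<1$, let
\[ \mathcal C_\eta(Q)=\inf\Bigl\{\sum_i(|Q_i|/|Q|)^{1-\eta}:\ \text{the }Q_i\subseteq Q\text{ are dyadic and cover }E\cap Q\Bigr\}. \]
If $Q',Q''$ are the halves of $Q$, then
\begin{equation}\label{recursion}
\mathcal C_\eta(Q)=\min\bigl\{1,\ 2^{\eta-1}(\mathcal C_\eta(Q')+\mathcal C_\eta(Q''))\bigr\}.
\end{equation}
Call $Q$ \emph{$\eta$-saturated} if $\mathcal C_\eta(Q)=1$. In that case, start with unit mass on $Q$ and repeatedly divide mass between halves in proportion to $\mathcal C_\eta$. By \eqref{recursion} and induction, this gives a probability measure $\nu_Q$ on $E\cap Q$ with
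\begin{equation}\label{frostman}
\nu_Q(\tilde Q)\le\mathcal C_\eta(\tilde Q)(|\tilde Q|/|Q|)^{1-\eta}\le(|\tilde Q|/|Q|)^{1-\eta}\qquad\text{for dyadic }\tilde Q\subseteq Q .
\end{equation}
The use of one interval of nearly maximal content comes from \cite{KOS}. We need saturated intervals at many related scales, so we count them.

\begin{lemma}\label{saturation}
If $\theta<\eta<1$, then for all $N$
\[ \sum_{n<N}\mu\{X:Q_n(X)\text{ is not $\eta$-saturated}\}\le\frac{\theta N+\log_2A}{\eta}. \]
\end{lemma}

\begin{proof}
Let $p_n$ be the $n$th summand, and let $\mathcal E_n=\sum\mu(Q)\log_2(\mathcal C_\eta(Q)/\mu(Q))$, summed over dyadic $Q$ of length $2^{-n}$ and positive mass. Clearly $\mathcal E_0\le0$. Any cover in the definition of $\mathcal C_\eta(Q)$ satisfies
\[ \sum_i(|Q_i|/|Q|)^{1-\eta}\ge\sum_i(|Q_i|/|Q|)^{1-\theta}\ge\frac{\mu(Q)}{A|Q|^{1-\theta}}. \]
Hence $\mathcal E_N\ge(1-\theta)N-\log_2A$. By concavity, the two halves of $Q$ contribute at most $\mu(Q)\log_2\bigl((\mathcal C_\eta(Q')+\mathcal C_\eta(Q''))/\mu(Q)\bigr)$ to $\mathcal E_{n+1}$. The sum $\mathcal C_\eta(Q')+\mathcal C_\eta(Q'')$ is at most $2\mathcal C_\eta(Q)$ if $Q$ is saturated, and equals $2^{1-\eta}\mathcal C_\eta(Q)$ otherwise. So $\mathcal E_{n+1}\le\mathcal E_n+1-\eta p_n$, and we sum over $n<N$.
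\end{proof}

\subsection{Selection of a scale}
Let $\mathcal J_n$ be the set of integers $j\ge0$ in $[dn-3,\,dn+2d+1]$. These are the scales that $g(x,t)$ can have when $t$ is comparable to $2^{-n}$.

\begin{lemma}\label{selection}
Let $\theta<\theta_0\le\kappa$ and $\beta=70\,\theta/(\delta\theta_0)$. For arbitrarily large $n$ there are a $\theta_1$-saturated interval $J$ of length $2^{-n}$ and a measure $\sigma$ on the left half of $J$ such that
\begin{enumerate}[(a)]
\item $\sigma$ has mass at least $1/5$, and $\sigma(Q)\le(|Q|/|J|)^{1-\kappa}$ for dyadic $Q\subseteq J$;
\item for $\sigma$-almost every $X$, at most $\beta d$ of the intervals $Q_j(X)$, $j\in\mathcal J_n$, fail to be $\theta_0$-saturated.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $X$ according to $\mu$, and $n$ uniformly in $\{0,\dots,N-1\}$. We let $N\to\infty$. By Lemma \ref{saturation}, $Q_n(X)$ is $\theta_1$-saturated with probability at least $\delta-o(1)$.

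Each $j$ belongs to $\mathcal J_n$ for at most seven values of $n$. So, by the same lemma, the expected number of $j\in\mathcal J_n$ with $Q_j(X)$ not $\theta_0$-saturated is at most $7\theta d/\theta_0+o(1)$. This number exceeds $\beta d$ with probability at most $\delta/10+o(1)$.

Next put $D_k=\log_2(2^k\mu(Q_k(X)))\le\theta k+\log_2A$ and $\Delta_k=D_{k+1}-D_k$. We estimate the probability that
\begin{equation}\label{concentration}
D_m-D_n>\kappa(m-n)\qquad\text{for some }m>n .
\end{equation}
Outside an event of probability $2^{-\theta N}$ we have $D_n\ge-\theta N$. Since $\theta<\kappa/4$, for large $N$ this forces $m\le2N$. For fixed $X$, the values of $n$ for which \eqref{concentration} holds with some $m\le2N$ can be covered greedily by disjoint intervals $[n,m)$. So there are at most $\kappa^{-1}\sum_{k<2N}(\Delta_k)_+$ of them.

If the mass of $Q_k(X)$ is split in proportions $q$ and $1-q$, then $(\Delta_k)_+\le|2q-1|/\log2$. By Pinsker's inequality, the conditional expectation of $\Delta_k$ is at least $(2q-1)^2/(2\log2)$. Thus $\mathbb E(\Delta_k)_+\le2(\mathbb E\Delta_k)^{1/2}$. As $\sum_{k<2N}\mathbb E\Delta_k\le2\theta N+\log_2A$, the Cauchy--Schwarz inequality shows that \eqref{concentration} has probability at most $4\sqrt\theta/\kappa+o(1)$. By \eqref{condition} this is at most $\delta/10+o(1)$.

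The two exceptional events have total probability at most $\delta/5+o(1)$. Hence there are $n\ge\sqrt N$ and a $\theta_1$-saturated $J$ of length $2^{-n}$, with $\mu(J)>0$, in which the exceptional points carry at most a quarter of the mass. Restrict $\mu/\mu(J)$ to the other points of $J$. This measure satisfies (b) and the upper bound in (a). Its restriction $\sigma$ to the left half of $J$ has mass at least $3/4-2^{\kappa-1}>1/5$.
\end{proof}

\subsection{A smoothing inequality that is uniform in the degree}
Let $\Omega$ be the convex set
\[ \Omega=\{(\xi,\zeta,T):|\xi|\le2,\ \tfrac1{32}\le\zeta-\xi\le2,\ \tfrac1{32}\le T\le64\}. \]
Fix a smooth $\chi$, supported in the interior of $\Omega$, that equals $1$ where $|\xi|\le\frac32$, $\frac1{24}\le\zeta-\xi\le\frac32$ and $\frac1{16}\le T\le32$. The model phase is
\[ S_d(\xi,\zeta,T)=T\,\phi(\zeta-\xi),\qquad\phi(u)=d\,(u^{1/d}-1). \]
Its derivatives of each order are bounded on $\Omega$ uniformly in $d$. For fixed $T$ it is a function of $\zeta-\xi$ and gives no smoothing. The gain below comes from averaging in $T$. The use of the Cauchy--Schwarz inequality to expose the curvature of a web is familiar; see \cite{Ch,DR}.

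\begin{lemma}\label{smoothing}
There is a constant $\eta_0>0$ with the following property. Let $\|S-S_d\|_{C^3(\Omega)}\le\eta_0$ and $\lambda\ge1$. Let $h$ be a smooth real function with $|h|\le1$ and $|h'|\le\lambda$, having a primitive $H$ with $|H|\le1/\lambda$. Let $\mathcal N(T)$ be the norm on $L^2(\R)$ of the integral operator with kernel $\chi(\xi,\zeta,T)\,h(S(\xi,\zeta,T))$. Then $\mathcal N$ has Lipschitz constant $O(\lambda)$, and
\[ \int\mathcal N(T)\,dT\lesssim\lambda^{-1/20}. \]
\end{lemma}

\begin{proof}
The first claim follows by differentiating the kernel. For the second, write $S^{ab}=S(\xi_a,\zeta_b,T)$ and similarly $\chi^{ab}$. The operator norm is at most the Schatten $4$-norm, so
\begin{equation}\label{box}
\int\mathcal N(T)^4\,dT\le\int\prod_{a,b\in\{1,2\}}\chi^{ab}\,h(S^{ab})\ d\xi_1\,d\xi_2\,d\zeta_1\,d\zeta_2\,dT .
\end{equation}
Define a vector field $V=\partial_T+p_1\partial_{\zeta_1}+p_2\partial_{\zeta_2}+q\,\partial_{\xi_2}$ by
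\[ p_b=-\frac{S_T^{1b}}{S_\zeta^{1b}},\qquad q=-\frac{S_T^{21}+p_1S_\zeta^{21}}{S_\xi^{21}}. \]
Then $VS^{11}=VS^{12}=VS^{21}=0$. The function $W=VS^{22}$ vanishes when $\zeta_2=\zeta_1$. It also vanishes when $\xi_2=\xi_1$, since then $q=0$. Therefore
\[ W=(\xi_2-\xi_1)(\zeta_2-\zeta_1)\,W_0, \]
where $W_0$ is an average of $\partial_{\xi_2}\partial_{\zeta_2}W$ over a rectangle. In particular $W_0$ differs by $O(\eta_0)$ from its value for $S=S_d$.

To compute that value, put $u_{ab}=\zeta_b-\xi_a$ and $G=\phi/\phi'=d(u-u^{1-1/d})$. For $S=S_d$ we have $p_b=-G(u_{1b})/T$ and $q=(G(u_{21})-G(u_{11}))/T$, so
\[ W=\phi'(u_{22})\bigl[G(u_{11})-G(u_{12})-G(u_{21})+G(u_{22})\bigr]. \]
Since $G''(u)=(1-1/d)u^{-1-1/d}$, we get $|W_0|\gtrsim1$. This persists for $S$ if $\eta_0$ is small.

In \eqref{box}, insert a smooth cutoff to the region where $|\xi_2-\xi_1|\ge\rho$ and $|\zeta_2-\zeta_1|\ge\rho$. The error is $O(\rho)$. Let $\Psi$ be the product of this cutoff and the four factors $\chi^{ab}$. Since $h(S^{22})=W^{-1}V[H(S^{22})]$ and $V$ annihilates the other three factors, the remaining integral equals
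\[ -\int h(S^{11})\,h(S^{12})\,h(S^{21})\,H(S^{22})\operatorname{div}(\Psi V/W)=O(\lambda^{-1}\rho^{-4}). \]
Taking $\rho=\lambda^{-1/5}$ bounds \eqref{box} by $O(\lambda^{-1/5})$, and H\"older's inequality completes the proof.
\end{proof}

\subsection{The counting form}
Let $\lambda_0$ be the least power of two with $\lambda_0\ge(C_1d^{\theta_1})^{40}$, where $C_1$ is a large constant. Put
\[ M=32\lambda_0,\qquad\theta_0=\min\{\kappa,\ \log(1.01)/\log M\}. \]
Then $1/\theta_0\lesssim1+\theta_1\log d$. Once $C_1$ is fixed, we choose $c_1$ in \eqref{condition} so small that $\theta<\theta_0$ and that $\beta d^{\theta_1}$ is as small as we please, with $\beta$ as in Lemma \ref{selection}.

Take $n,J,\sigma$ from that lemma and write $\tau=2^{-n}$. The symbol $o(1)$ now refers to $n\to\infty$ with everything else fixed. Let $\nu$ be the measure \eqref{frostman} on $J$ with $\eta=\theta_1$. For a $\theta_0$-saturated interval $Q$, let $\nu_Q$ be the measure \eqref{frostman} with $\eta=\theta_0$. Let $Q^-$ be the first eighth of $Q$ and $Q^+$ its last three quarters.

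For small $w>0$ define $Y(x,w)=x+t$, where $t>0$ is the small solution of $g(x,t)=w$. The implicit function theorem, applied in the variable $t^{1/p}$, gives
\begin{equation}\label{inverse}
Y(x,w)=x+w^{1/d}\,b(x,w^{1/(dp)}),\qquad b\text{ smooth},\quad b(x,0)=c(x,0)^{-1/d}.
\end{equation}
Fix a smooth $\varphi\ge0$ of integral $1$, supported in $[-1,1]$, with $\varphi\ge1/2$ on $[-1/2,1/2]$. Put
\[ \nu_\lambda(Y)=d\lambda\int\varphi\bigl(d\lambda(Y-y)/\tau\bigr)\,d\nu(y), \]
where $d\lambda$ means the product of $d$ and $\lambda$, and define
\begin{equation}\label{form}
\Lambda(\lambda)=\frac1d\int\sum_{Q}\ \int_{Q^-}\!\int_{Q^+}\nu_\lambda\bigl(Y(x,z-x)\bigr)\,d\nu_Q(z)\,d\nu_Q(x)\ d\sigma(X).
\end{equation}
The sum runs over those $Q=Q_j(X)$, $j\in\mathcal J_n$, that are $\theta_0$-saturated. We will prove that for large $n$
\begin{equation}\label{twobounds}
\Lambda(\lambda_0)\gtrsim1,\qquad|\Lambda(2\lambda)-\Lambda(\lambda)|\lesssim d^{\theta_1}\lambda^{-1/40}\quad\text{for all }\lambda\ge\lambda_0,
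\end{equation}
with constants independent of $C_1$.

These bounds finish the proof. If $C_1$ is large, they give $\Lambda(2^k\lambda_0)>0$ for all $k$. So there are $x,y,z\in E$, with $x\in Q^-$ and $z\in Q^+$ for one of finitely many $Q$, such that $|Y(x,z-x)-y|\le\tau/(2^k\lambda_0d)$. By compactness, $y=Y(x,z-x)$ for some $x,y,z\in E$ with $z-x>0$. Then $t=y-x$ satisfies $0<t\lesssim\tau$ and $z=x+g(x,t)$.

\subsection{The main term}
Let $X$ lie in the left half of $J$ and $y$ in its last quarter, so that $\tau/4\le y-X\le\tau$. By \eqref{frostman} the last quarter has $\nu$-mass at least $1/5$. So these pairs have $(\sigma\times\nu)$-measure at least $1/25$. Put $\ell=g(X,y-X)$ and define $j=j(X,y)$ by
\[ \tfrac13\,2^{-j}<\ell\le\tfrac23\,2^{-j}. \]
Then $j\in\mathcal J_n$.

Since $t\,\partial_tg/g=d+o(1)$, the points $y$ with a given value of $j(X,y)$ fill an interval of length $O(\tau/d)$. Its $\nu$-mass is $O(d^{\theta_1-1})$. By Lemma \ref{selection}(b), the pairs $(X,y)$ for which $Q=Q_{j(X,y)}(X)$ is not $\theta_0$-saturated have measure $O(\beta d^{\theta_1})$, which is at most $1/50$.

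Fix one of the remaining pairs, and divide $Q$ into $M$ equal intervals, numbered from $0$. Each has $\nu_Q$-mass at most $M^{\theta_0-1}\le1.01/M$. Since the total mass is $1$, at most $M/50$ of them have mass less than $1/(2M)$. Let $k=\lfloor M\ell/|Q|\rfloor$. For $0\le i<M/8$, interval $i$ lies in $Q^-$ and interval $i+k$ lies in $Q^+$. For at least $M/12$ values of $i$, both have mass at least $1/(2M)$. Hence
\[ (\nu_Q\times\nu_Q)\bigl\{(x,z)\in Q^-\times Q^+:|z-x-\ell|\le6\ell/M\bigr\}\ge\frac1{48M}. \]
For such $(x,z)$, formula \eqref{inverse} and $|Q|=o(\tau)$ give
\[ |Y(x,z-x)-y|\le\frac{12\tau}{dM}+o(\tau)\le\frac{\tau}{2d\lambda_0}. \]
Expanding $\nu_{\lambda_0}$ in \eqref{form} and keeping only $j=j(X,y)$, we obtain
\[ \Lambda(\lambda_0)\ge\frac{\lambda_0}2\cdot\frac1{48M}\cdot\frac1{50}\gtrsim1 . \]

\subsection{The error terms}
For $y_0\in\R$ and $(\xi,\zeta,T)\in\Omega$, put $X=y_0-\tau T$, $\ell=g(X,\tau T)$ and
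\[ S_{y_0}(\xi,\zeta,T)=\frac d\tau\Bigl[Y\bigl(X+\ell\xi,\ \ell(\zeta-\xi)\bigr)-y_0\Bigr]. \]
Write $u=\zeta-\xi$. By \eqref{inverse},
\[ S_{y_0}=d\Bigl[\frac{\ell\xi}\tau+T\bigl(u^{1/d}\varrho-1\bigr)\Bigr],\qquad\varrho=c\bigl(X,(\tau T)^{1/p}\bigr)^{1/d}\,b\bigl(X+\ell\xi,(\ell u)^{1/(dp)}\bigr). \]
As $\tau\to0$ we have $\ell/\tau\to0$ and $\varrho\to1$ in $C^3(\Omega)$, uniformly in $y_0$. So for large $n$, Lemma \ref{smoothing} applies to every $S_{y_0}$.

Fix $\lambda\ge\lambda_0$ and let $\Gamma=C_2(d\lambda)^{\theta_1}$. Define
\[ h_{y_0}(s)=\Gamma^{-1}(\nu_{2\lambda}-\nu_\lambda)(y_0+\tau s/d). \]
The function $2\varphi(2\,\cdot)-\varphi$ has a compactly supported primitive, and $\nu$ gives mass $O((d\lambda)^{\theta_1-1})$ to intervals of length $2\tau/(d\lambda)$. So $h_{y_0}$ satisfies the hypotheses of Lemma \ref{smoothing} if the constant $C_2$ is large. Let $\mathcal N_{y_0}(T)$ be the corresponding operator norm.

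Fix $X$ and an interval $Q=Q_j(X)$ occurring in \eqref{form}. Let $I_j(X)$ be the set of $T\in[1/16,32]$ for which $\ell=g(X,\tau T)$ lies in $[|Q|,2|Q|)$. The definition of $\mathcal J_n$ ensures that $\ell$ takes every value in this range. Hence $I_j(X)$ is an interval of length $\gtrsim1/d$, and these intervals are disjoint for different $j$.

Take $T\in I_j(X)$ and $y_0=X+\tau T$, and substitute $x=X+\ell\xi$, $z=X+\ell\zeta$. On $Q^-\times Q^+$ we have $|\xi|\le1$ and $1/16\le\zeta-\xi\le1$, and
\[ (\nu_{2\lambda}-\nu_\lambda)(Y(x,z-x))=\Gamma\,h_{y_0}\bigl(S_{y_0}(\xi,\zeta,T)\bigr). \]
Mollify the two measures in $\xi$ and $\zeta$ at scale $\lambda^{-2}$. This changes the integral of $h_{y_0}(S_{y_0})$ by $O(\lambda^{-1})$ and keeps the product measure inside the region where $\chi=1$. By \eqref{frostman} and $\theta_0\le\kappa$, each mollified measure has $L^2$ norm $O(\lambda^\kappa)$. The contribution of $Q$ to the inner double integral is therefore $O\bigl(\Gamma(\lambda^{2\kappa}\mathcal N_{X+\tau T}(T)+\lambda^{-1})\bigr)$. Averaging over $T\in I_j(X)$ and summing in $j$, we obtain
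\begin{equation}\label{error}
|\Lambda(2\lambda)-\Lambda(\lambda)|\lesssim\Gamma\lambda^{2\kappa}\iint\mathcal N_{X+\tau T}(T)\,dT\,d\sigma(X)+\Gamma\lambda^{-1}.
\end{equation}

The double integral in \eqref{error} equals
\[ \frac1\tau\iint\mathcal N_{y_0}\Bigl(\frac{y_0-X}\tau\Bigr)\,d\sigma(X)\,dy_0, \]
where $y_0$ ranges over an interval of length $O(\tau)$. Fix $y_0$. By Lemma \ref{selection}(a), the distribution of $(y_0-X)/\tau$ gives mass $O(\lambda^{2\kappa-2})$ to intervals of length $\lambda^{-2}$. On each such interval $\mathcal N_{y_0}$ varies by $O(\lambda^{-1})$. So by Lemma \ref{smoothing} the integral in $X$ is
\[ \lesssim\lambda^{2\kappa}\int\mathcal N_{y_0}(T)\,dT+\lambda^{-1}\lesssim\lambda^{2\kappa-1/20}. \]
Since $\theta_1\le\kappa$, the right side of \eqref{error} is $O(d^{\theta_1}\lambda^{5\kappa-1/20})=O(d^{\theta_1}\lambda^{-1/40})$. This proves \eqref{twobounds} and Theorem \ref{existence}. \qed

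\section{Proof of Theorems \ref{main} and \ref{criterion}}\label{proofs}

\subsection{Functions with a contact order}
Let $f$ have contact order $d$. By the implicit function theorem, its zero set near the diagonal is
\[ x_3-x_1=(x_2-x_1)^d\,c(x_1,x_2-x_1), \]
where $c$ is analytic and $c(x,0)=-a(x)/\partial_3f(x,x,x)$. This function of $x$ has finitely many zeros in $[0,1]$. On the diagonal $f=\partial_2f=0$, so $\partial_1f=-\partial_3f$. Exchanging $x_1$ and $x_3$ therefore preserves the contact order and reverses the sign of $c(x,0)$.

If $\dim E>1-\theta_d$, then some compact piece of $E$ of dimension greater than $1-\theta_d$ lies in an interval on which $c(x,0)$ has constant nonzero sign. We may take the sign to be positive. Theorem \ref{existence} then yields a nontrivial zero. This proves the upper bounds for $s(f)$ in Theorem \ref{main}.

For the lower bounds, work on a short interval on which $c(x,0)\ne0$, and let $\Phi$ satisfy $\Phi'(x)=|c(x,0)|^{1/(d-1)}$. At a nontrivial zero of $f$, the numbers $t=|\Phi(x_2)-\Phi(x_1)|$ and $w=|\Phi(x_3)-\Phi(x_1)|$ are positive and obey $w=t^d(1+O(t))$. If the interval is short enough, they satisfy \eqref{approx}. So $f$ is avoided by the preimage under $\Phi$ of a translate of a small piece of the set in Proposition \ref{avoid}. This completes the proof of Theorem \ref{main}. \qed

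\subsection{General analytic functions}
Apply Lemma \ref{sheets} of the appendix. Suppose first that on one of its intervals every sheet has exponent $1$; this includes the case of no sheets. Fix a point $x_0$ of that interval. There are finitely many $\gamma\in(0,1/2]$ such that every nontrivial zero near $(x_0,x_0,x_0)$, suitably labelled $x,y,z$, has $(z-x)/(y-x)$ close to one of them. The error tends to zero as the neighbourhood shrinks. In particular \eqref{nocusp} holds near $x_0$.

Let $\varepsilon>0$. For each such $\gamma$, take $\delta$ and $F$ from Proposition \ref{behrend}, and impose the constraints $(\delta^k,\delta^kF)$ for $k\ge0$. They contribute at most $\varepsilon+\log11/\log(1/\delta)$ to the upper limit in Lemma \ref{glue}. By compactness, $F$ contains no triple with $|y-x|\ge\delta$ whose ratio is sufficiently close to $\gamma$. A set obeying the constraints therefore contains no triple with such a ratio at any scale below $1$. Translating a small piece of it to $x_0$, we avoid $f$ with a set of dimension $1-O(\varepsilon)$. Thus $s(f)=1$.

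Otherwise every interval of Lemma \ref{sheets} carries a sheet of exponent $d>1$. Then \eqref{nocusp} fails on every $I$. Let $\theta$ be the least $\theta_d$ over these finitely many exponents. A compact set of dimension greater than $1-\theta$ has a compact piece of dimension greater than $1-\theta$ inside one of the intervals. Theorem \ref{existence}, applied to this piece or to its reflection, gives a nontrivial zero. So $s(f)\le1-\theta$.

Finally, let $f$ be nonsingular with $s(f)<1$. Then $f$ vanishes on the diagonal, since otherwise a short interval would avoid it. So the three partial derivatives sum to zero there. If none of them vanished at some point of the diagonal, \eqref{nocusp} would hold nearby. By analyticity one of them, say $\partial_2f$, vanishes on the whole diagonal, and then $\partial_3f\ne0$ there. If $f(x,x+t,x)$ vanished identically, the zero set near the diagonal would be $x_3=x_1$, and $s(f)$ would be $1$. Hence $f$ has a contact order. \qed

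\section{Appendix}

We use two standard facts about globally subanalytic sets. The first is cell decomposition \cite{DM}. The second is Paw\l ucki's Puiseux theorem with parameters \cite{Paw}. It says that if $r(x,t)$ is bounded, continuous and globally subanalytic on $\{x\in I,\ 0<t<t_0(x)\}$, where $I$ is an interval and $t_0$ is positive and continuous, then there is $p\in\mathbb N$ such that $r(x,t^p)$ extends analytically to a neighbourhood of $(x_0,0)$ for all but finitely many $x_0\in I$.

\begin{lemma}\label{sheets}
There is a finite set whose complement in $[0,1]$ is a union of open intervals with the following property. Along the diagonal over each interval, the nontrivial zeros of $f$ form a finite union of sheets. Up to a permutation of the coordinates, each sheet is
\[ \bigl(x,\ x\pm t,\ x\pm t^d\,c(x,t^{1/p})\bigr),\qquad t>0\text{ small}, \]
with equal signs. Here the exponent $d\ge1$ is rational, $c$ is analytic and positive near each point $(x,0)$ over the interval, and $c(x,0)\le1/2$ if $d=1$.
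\end{lemma}

\begin{proof}
Three distinct reals can be written as $x,\ x\pm t,\ x\pm rt$ with $t>0$ and $0<r\le1/2$, by taking $x$ to be an endpoint nearest to the middle point. Fix the sign and the permutation. The set of $(x,t,r)$ with $x\in[0,1]$ and $t$ small that give a zero of $f$ is globally subanalytic and has empty interior. By cell decomposition, outside finitely many values of $x$ and for $0<t<t_0(x)$, it is a finite union of graphs of continuous globally subanalytic functions $r(x,t)$. By Paw\l ucki's theorem, after removing finitely many more values of $x$, each $r(x,t^p)$ is analytic at $t=0$. The first Taylor coefficient in $t$ that is not identically zero on a given interval is analytic and globally subanalytic in $x$, so it has finitely many zeros. Removing these as well gives $r=t^{d-1}c(x,t^{1/p})$ with $c(x,0)>0$.
\end{proof}

\end{document}
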